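\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\e{\varepsilon}
\def\om{\omega}
\def\mP{{\mathbb P}}
\def\mE{{\mathbb E}}
\def\mZ{{\mathbb Z}}
\def\cC{{\mathcal C}}
\def\cD{{\mathcal D}}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cG{{\mathcal G}}
\def\cK{{\mathcal K}}
\def\cL{{\mathcal L}}
\def\cO{{\mathcal O}}
\def\cR{{\mathcal R}}
\def\Var{\operatorname{Var}}
\def\osc{\operatorname{osc}}
\def\geq{\geqslant}
\def\leq{\leqslant}
\allowdisplaybreaks

\begin{document}
\title[Near-optimal paths and stability of geodesics]{On Near-Optimal Paths and the Stability of Geodesics in Exponential Last Passage Percolation}
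\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine two critical exponents of planar last passage percolation with exponential weights. The cheapest path that avoids $\delta n$ vertices of the geodesic from $(0,0)$ to $(n,n)$ loses weight $\delta^{4/3}n^{1/3}$. Resampling each weight with probability $\tau n^{-1/3}$ moves an expected fraction $\tau^{1/2}$ of the geodesic. Both estimates are two-sided and hold up to powers of $\log(1/\delta)$ and $\log(1/\tau)$, with no loss in $n$. In particular, the overlap conjecture of Ahlberg, Deijfen and Sfragara holds for exponential weights.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\om=(\om_v)_{v\in\mZ^2}$ be independent exponential random variables of mean one. Consider the optimization problem
\[
T_n=\max_\gamma\om(\gamma),\qquad \om(\gamma):=\sum_{v\in\gamma}\om_v,
\]
where $\gamma$ runs over the up-right paths from $(0,0)$ to $(n,n)$. The maximizer $\pi$ is called the geodesic. One may ask how much weight has to be given up in order to avoid a prescribed part of it, that is, how large
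\begin{equation}\label{Delta}
\Delta_n(\delta):=\min\{T_n-\om(\gamma):\ |\pi\setminus\gamma|\geq\delta n\}
\end{equation}
is. One may also replace each weight, independently with probability $t$, by a fresh copy, and ask how much of $\pi$ is left in the new geodesic $\pi^t$.

The known fluctuation scales, $n^{1/3}$ for $T_n$ and $n^{2/3}$ for $\pi$, do not answer these questions. Two paths can be indistinguishable on the scale $n^{2/3}$ and still have almost no common vertex, so all smaller scales have to be controlled as well.

We first recall what is known. Aldous and Percus \cite{AP} proposed to classify random optimization problems by the exponent which relates the excess cost of a near-optimal solution to its distance from the optimum. The exponent is $2$ for minimal spanning trees and for a one-dimensional dynamic programming problem \cite{ABL1,ABL2}. For directed paths the excess has to be measured on a smaller scale: Chatterjee \cite{Ch} showed that Gaussian polymers have many almost disjoint paths within $o(n)$ of the optimum. The droplet picture of Zhang \cite{Zh} and Fisher--Huse \cite{FH} predicts that the right scale is $n^{1/3}$, and that a small perturbation makes the ground state jump with probability of order $t^{1/2}n^{1/6}$ (see Sales--Yoshino \cite{SY}).

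The closest rigorous work is that of Ganguly and Hammond on Brownian last passage percolation. In \cite{GH1} they bounded the probability of distant near ground states. In \cite{GH2} they proved that the overlap of the two geodesics is of order $n$ when $t$ is below $n^{-1/3}$ by a subpolynomial factor, and is $o(n)$ when $t\gg n^{-1/3}$. Bhatia \cite{Bh} has recently studied the critical time scale and the overlap in the same model, and obtained a non-trivial dynamics on the directed landscape. On the lattice, Ahlberg, Deijfen and Sfragara \cite{ADS} proved that $\mE|\pi\cap\pi^t|=o(n)$ for $t\gg\Var(T_n)/n$, and conjectured that this overlap is of order $n$ for $t\ll\Var(T_n)/n$. For noise sensitivity of the passage time itself we refer to \cite{AHT}.

The first aim of this paper is to prove the predicted jump exponent. In Section 4 we show that, for small $\tau=tn^{1/3}$ and large $n$,
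\begin{equation}\label{intro1}
\mE|\pi\setminus\pi^t|=\tau^{1/2+o(1)}\,n.
\end{equation}
The second aim is to find the exponent of near-optimal solutions. In Section 5 we show that, for small $\delta$ and large $n$, with high probability
\begin{equation}\label{intro2}
\Delta_n(\delta)=\delta^{4/3+o(1)}\,n^{1/3}.
\end{equation}
The errors are powers of $\log(1/\tau)$ and $\log(1/\delta)$, and do not depend on $n$. To our knowledge, neither two-sided estimate was known in any model of last passage percolation. We do not remove the logarithms, and we treat only exponential weights.

Both results rest on an upper bound for the probability of a cheap detour from $\pi$, proved in Section 3. This bound and the upper bound in (\ref{intro1}) follow the plan of \cite{GH1,GH2}: a wide detour produces two almost equal peaks in a weight profile, and a narrow one is excluded by Harris' inequality. We estimate the peaks by an explicit deformation of a Gelfand--Tsetlin pattern, so that no comparison with Brownian motion is needed. The opposite bounds require us to produce cheap detours. We obtain them from the chaotic regime through an isoperimetric inequality of Buser's type, and then use an exchangeable pair to show that one of them is present in a typical environment.

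Finally, Section 6 contains two applications: the conjecture of \cite{ADS} for exponential weights, and the exact energy scale at which a second valley appears.

\section{Framework and Preliminaries}

All paths are up-right. For $u\leq v$ in $\mZ^2$, let $T(u,v)$ be the largest weight of a path from $u$ to $v$, both endpoints included. Almost surely all maximizers are unique. Set
\[
g(a,b):=(\sqrt a+\sqrt b)^2,\qquad \bar T(u,v):=T(u,v)-g(v-u).
\]
The function $g$ is increasing and superadditive. The pair $(u,v)$ has \emph{height} $v_2-u_2$ and \emph{slope} $(v_1-u_1)/(v_2-u_2)$. Row $k$ is $\mZ\times\{k\}$. If a path $\gamma$ contains the edge from $(x,k)$ to $(x,k+1)$, we write $\gamma_k=x$.

\begin{definition}
A detour is a path $\gamma$ with at least three vertices, whose endpoints $a,b$ lie on $\pi$ and whose other vertices do not. Its cost is $T(a,b)-\om(\gamma)$, its height is $b_2-a_2$, and it covers the rows $a_2\leq k<b_2$.
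\end{definition}

A detour avoids $|b-a|_1-1\geq b_2-a_2$ vertices of $\pi$. Every path $\gamma$ from $(0,0)$ to $(n,n)$ is obtained from $\pi$ by detours which cover disjoint sets of rows. Their costs add up to $T_n-\om(\gamma)$, and $\gamma_k\neq\pi_k$ exactly when one of them covers row $k$.

The letters $c,C$ stand for positive absolute constants which may vary from line to line. We shall use the following known results.

\begin{theorem}\label{known}
The following hold for large $r$ and $n$, uniformly over slopes in $[10^{-3},10^3]$.
\begin{enumerate}[(i)]
\item Let $P$ be a parallelogram of height $r$, with two horizontal sides of length at most $10r^{2/3}$ and two sides of such a slope. Then
\[
\mP\Big(\sup_{u,v\in P,\ v_2-u_2\geq r/10}|\bar T(u,v)|\geq xr^{1/3}\Big)\leq Ce^{-cx}.
\]
\item If $(u,v)$ has height $r$, then $\mE\bar T(u,v)\leq-cr^{1/3}$.
\item $\mP(\max_{v\in\pi}|v_1-v_2|\geq xn^{2/3})\leq Ce^{-cx}$.
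\item For $\rho\in(0,1)$, let $G^\rho$ be the passage time from $(-1,-1)$ when the weights in row $-1$ have rate $\rho$ and those in column $-1$ have rate $1-\rho$. Along each row, the increments of $G^\rho$ are independent exponentials of rate $\rho$. Let $v_2=r$, $\zeta=1/\partial_1g(v)$ and $|\rho-\zeta|\geq r^{-1/3}$. Except with probability $Ce^{-cr|\rho-\zeta|^3}$, the maximizer for $G^\rho(v)$ starts vertically if $\rho>\zeta$ and horizontally if $\rho<\zeta$.
\end{enumerate}
\end{theorem}

Parts (i) and (iii) come from \cite[Theorem 4.2 and Proposition 4.7]{BGZ}, which build on \cite{LR,BSS}. The parallelograms there have antidiagonal short sides, and our form follows by a finite covering. Part (ii) follows from (i) and convergence to the Tracy--Widom law \cite{Jo,Js}, whose mean is negative. For (iv) see \cite{BCS,EJS}.

The next lemma is the usual comparison with the stationary model (cf. \cite{CP}).

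\begin{lemma}\label{osc}
Let $U,V$ be horizontal segments of length at most $w$ at vertical distance $r$, where $1\leq w\leq r^{2/3}$. Assume that all pairs in $U\times V$ have slope in $[1/4,4]$. Then
\[
\mP\big(\osc_{U\times V}\bar T>x\sqrt w\big)\leq Ce^{-c(x\wedge r^{1/3})},\qquad \mE\osc_{U\times V}\bar T\leq C\sqrt w.
\]
\end{lemma}
\begin{proof}
We may assume $C\leq x\leq cr^{1/3}$. First let $U=\{0\}$. On $V$ the parameter $\zeta$ varies by $O(r^{-1/3})$. Fix one of its values and put $\rho_\pm=\zeta\pm xr^{-1/3}$. By Theorem \ref{known}(iv), except with probability $Ce^{-cx^3}$, the $\rho_-$-maximizer to the left end of $V$ starts horizontally and the $\rho_+$-maximizer to the right end starts vertically. Crossing of paths then gives, for $z\leq z'$ in $V$,
\[
G^{\rho_+}(z')-G^{\rho_+}(z)\leq T(0,z')-T(0,z)\leq G^{\rho_-}(z')-G^{\rho_-}(z).
\]
The means of the two bounds differ from $g(z')-g(z)$ by at most $Cxr^{-1/3}w\leq Cx\sqrt w$. The exponential maximal inequality for random walks proves the tail bound in this case. By symmetry it also holds when $V$ is a point.

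In general, let $u^-$ be the left end of $U$. By crossing of paths, $T(u,v)-T(u^-,v)$ is monotone in $v\in V$, so it lies between its values at the two ends of $V$. The mixed second differences of $g$ are $O(w^2/r)=O(\sqrt w)$. Hence three applications of the special cases prove the tail bound. Integrating it, and using Theorem \ref{known}(i) with the Cauchy--Schwarz inequality for $x>r^{1/3}$, we get the bound on the mean.
\end{proof}

We fix a small absolute constant $\e_0$. A \emph{resolution} is a number $\e\in[n^{-1/100},\e_0]$; in particular $n$ is large. We write
\[
A=A(\e):=\log^2(1/\e),
\]
and call an event \emph{negligible} if its probability is at most $Ce^{-cA}$. A union of $\e^{-C}$ uniformly negligible events is negligible, and so is an event of probability $Ce^{-n^c}$.

\begin{lemma}\label{reg}
Outside a negligible event the following hold.
\begin{enumerate}[(a)]
\item $|v_1-v_2|\leq An^{2/3}$ for all $v\in\pi$.
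\item Every pair $u\leq v$ on $\pi$ with $|v-u|_1\geq n^{1/100}$ has slope in $[0.9,1.1]$.
\item Let $u\leq v$ belong to $\{z\in[0,n]^2:|z_1-z_2|\leq2An^{2/3}\}$ and have height $H$. If the slope is in $[1/2,2]$, or if $|v-u|_1\leq n^{1/100}$, then
\[
|\bar T(u,v)|\leq A\,(H\vee\e^{95}n)^{1/3}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(a). This is Theorem \ref{known}(iii).

(b). Let $\ell=\lceil n^{1/200}\rceil$. By concatenation, it suffices to show that pairs on $\pi$ with $|v-u|_1=\ell$ have slope in $[0.95,1.05]$. By symmetry assume $u_2\geq n/3$. Apply Lemma \ref{osc} and its transpose with $x=\ell^{1/4}$, and take a union bound over $O(n^2)$ segments. In view of (a), we get
\[
T(u,v)\geq T(0,v)-T(0,u)\geq g(v)-g(u)-2\ell^{3/4}=(2-o(1))\ell.
\]
On the other hand, write $v-u=(a,b)$. Theorem \ref{known}(i), monotonicity and a union bound give
\[
T(u,v)\leq g\big(a\vee(\ell/100),\,b\vee(\ell/100)\big)+o(\ell).
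\]
This is at most $(2-c)\ell$ if the slope is outside $[0.95,1.05]$. Both union bounds fail with probability at most $Ce^{-n^c}$.

(c). Short pairs cause no difficulty, since outside a negligible event all weights in $[0,n]^2$ are at most $\log^2n$, while $(\e^{95}n)^{1/3}\geq n^{1/60}$. For dyadic $H$, the other pairs with height in $[H,2H)$ are covered by $CA^2(n/H)^3$ parallelograms as in Theorem \ref{known}(i). Apply that estimate with $x=cA(1\vee\e^{95}n/H)^{1/3}$ and sum over $H$.
\end{proof}

We now turn to resampling. Let $S$ be an interval of rows. We denote by $\om^t$ the environment in which each weight in these rows is replaced, independently with probability $t$, by a fresh copy. Its passage times and geodesic are $T^t$ and $\pi^t$. Detours and their costs always refer to $\om$ and $\pi$. Let $\cF_S$ be generated by the weights outside $S$. If $X=X(\om)$ takes finitely many values, the Efron--Stein decomposition of the indicators $1_{\{X=x\}}$ gives
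\begin{equation}\label{ES}
\mP\big(X(\om)=X(\om^t)\big)=\sum_{j\geq0}w_j(1-t)^j,\qquad w_j\geq0,\quad\sum_jw_j=1.
\end{equation}
The same holds conditionally on $\cF_S$. Likewise, $\mP(v\in\pi\cap\pi^t\mid\cF_S)$ is a nonnegative combination of powers of $1-t$.

The following inequality is due to Ahlberg, Deijfen and Sfragara \cite{ADS}. We include their argument because we need a conditional version.

\begin{lemma}\label{chaos}
For $0<s\leq1$,
\[
s\,\mE\big(|\pi\cap\pi^s\cap(\mZ\times S)|\ \big|\ \cF_S\big)\leq\Var(T_n\mid\cF_S).
\]
\end{lemma}
\begin{proof}
Work conditionally on $\cF_S$, and set $Q(t)=\mE(T_nT_n^t)$. Then $-Q'(t)$ is the sum, over the vertices $v$ in the rows of $S$, of the expected covariance of $T_n$ and $T^t_n$ when both use one exponential weight $z$ at $v$ and all other weights are frozen. Up to additive constants these functions of $z$ are $(z-\kappa)_+$ and $(z-\kappa')_+$, where $\kappa,\kappa'\geq0$ are the levels above which $v$ lies on the geodesics. If $\kappa\leq\kappa'$, say, their covariance is
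\[
e^{-\kappa'}(2+\kappa'-\kappa)-e^{-\kappa-\kappa'}\geq e^{-\kappa'}.
\]
The right side bounds the conditional probability that $v\in\pi\cap\pi^t$. Integrate over $t\in[0,1]$ and use that the expected overlap decreases in $t$.
\end{proof}

The last lemma of this section is an inequality of Buser's type. Its proof combines the semigroup argument of Ledoux \cite{Le} with a random partition of the coordinates, as in \cite{Pe,EKLM}.

\begin{lemma}\label{buser}
Let $X$ be a function of the weights in $[0,n]^2$ with finitely many values, and set $p(\om)=\mP(X(\om^t)\neq X(\om)\mid\om)$. If $0<4t\leq s\leq1/4$, then
\[
\mP\big(X(\om^s)\neq X(\om)\mid\cF_S\big)\leq32\sqrt{s/t}\ \mE\big(\sqrt p\mid\cF_S\big).
\]
\end{lemma}
\begin{proof}
Work conditionally on $\cF_S$. Let $m=\lfloor1/t\rfloor$. Form disjoint random blocks $B_1,\dots,B_m$ by putting each vertex in the rows of $S$, independently, into $B_i$ with probability $t$. Attach independent fair signs to the values of $X$, and let $f$ be the sign of $X$.

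Freeze the blocks and the signs. Let $D_i=I-\mE_i$, where $\mE_i$ integrates over the weights in $B_i$. Resampling each block with probability $u$ has transition operator $P_u=\prod_i(I-uD_i)$, and
\[
-\frac{d}{du}\mE(fP_uf)=\sum_i\mE(D_if\cdot h_i),\qquad h_i:=D_i\prod_{l\neq i}(I-uD_l)f.
\]
Given $\om$, the covariance of the resampled $f$ with the indicator that $B_i$ is resampled equals $-u(1-u)h_i$. Bessel's inequality therefore gives $\sum_ih_i^2\leq1/(u(1-u))$. Hence
\[
1-\mE(fP_uf)\leq4\sqrt u\ \mE\Big(\sum_i(D_if)^2\Big)^{1/2}.
\]

Now average over the blocks and the signs. The average of $(D_if)^2$ is at most $4p(\om)$, so the right side becomes at most $8\sqrt{um}\,\mE\sqrt p$. The left side becomes $\mP(X(\om^{tN})\neq X(\om))$, where $N$ is an independent binomial variable with parameters $m,u$. Take $u=4s$. Then $\mE N\geq2s/t\geq8$, and Chebyshev's inequality gives $\mP(tN\geq s)\geq1/2$. The result follows from the monotonicity in (\ref{ES}).
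\end{proof}

\section{Detours of Small Cost}

In this section $\e$ is a fixed resolution. For $0\leq k<n$ and $0\leq x\leq n$, set
\[
F_k(x):=T\big(0,(x,k)\big)+T\big((x,k+1),(n,n)\big).
\]
This profile attains its maximum $T_n$ at $x=\pi_k$. We first show that a second peak of almost the same height is unlikely. Like the Brownian estimates in \cite{CH,GH1}, the proof uses a Gibbs property.

\begin{lemma}\label{twin}
For $\e^{64}n^{2/3}\leq y\leq n^{2/3}$ and $D>0$,
\[
\mP\big(\exists x:\ |x-\pi_k|>y,\ F_k(x)\geq T_n-D\big)\leq\frac{CAD}{\sqrt y}+Ce^{-cA}.
\]
\end{lemma}
\begin{proof}
By symmetry assume $k\geq(n-1)/2$. Put $\lambda(x)=T(0,(x,k))$, and $F_k(x)=-\infty$ for $x>n$.

Apply the Robinson--Schensted--Knuth correspondence to the weights in $[0,2n]\times[0,k]$. It is a volume preserving bijection onto pairs of Gelfand--Tsetlin patterns with a common shape, and the total weight is a function of that shape (see \cite{Zy}). Thus, given the shape, the patterns are uniformly distributed. In one of them, $\lambda(x)$ is the largest entry of level $x$. Let $\mu(x)$ be the second entry. The only constraints involving $\lambda$ are
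\begin{equation}\label{GT}
\mu(x+1)\leq\lambda(x)\leq\lambda(x+1).
\end{equation}

Let $m=\lfloor y/3\rfloor$. For $p\in m\mZ$ put $J=[p,p+m]$ and $J^+=(p-m,p+2m)$. By Lemma \ref{reg}(a) it is enough to consider the intervals $J$ which meet $[0,n]\cap[k-An^{2/3},k+An^{2/3}]$. There are at most $\e^{-C}$ of them. Set
\begin{gather*}
G_J=\max_JF_k-\max_{[0,n]\setminus J^+}F_k,\\
Z_1=\lambda(p)-\lambda(p-m),\qquad Z_2=\lambda(p+2m)-\lambda(p+m).
\end{gather*}
If $\pi_k\in J$, the event in the lemma implies $0\leq G_J\leq D$. By Lemma \ref{osc}, the complement of
\[
\cR_J:=\{Z_1\wedge Z_2\geq m,\ |Z_1-Z_2|\leq A\sqrt m\}
\]
is negligible.

Condition on the weights above row $k$ and on all entries of the patterns except $(\lambda(x))_{x\in J^+}$. This vector is then uniform on the polytope (\ref{GT}). For $0\leq s\leq\sqrt m/A$, define a map $\Phi_s$ on $\cR_J$ as follows. Multiply the $m$ increments of $\lambda$ on $[p-m,p]$ by $1+s/Z_1$, keep those on $J$, and multiply the $m$ increments on $[p+m,p+2m]$ by $1-s/Z_2$.

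The new $\lambda$ is increasing, is nowhere smaller than the old one, and agrees with it outside $J^+$. So (\ref{GT}) is preserved. Moreover $\lambda$ is raised by exactly $s$ on $J$, whence $G_J\circ\Phi_s=G_J+s$.

As coordinates take $Z_1$, the increments on $J$, and the two outer groups of increments divided by their sums. In these coordinates Lebesgue measure has density $(Z_1Z_2)^{m-1}$, and $\Phi_s$ is the translation of $Z_1$ by $s$. Therefore $\Phi_s$ is injective, and on $\cR_J$ its Jacobian is
\[
\Big(1+\frac{s(Z_2-Z_1-s)}{Z_1Z_2}\Big)^{m-1}\geq\Big(1-\frac2m\Big)^{m-1}\geq\frac1{10}.
\]
For $s=0,2D,4D,\dots$ the images of $\cR_J\cap\{0\leq G_J\leq D\}$ are disjoint subsets of $\{G_J\geq0\}$, and on the latter event $\pi_k\in J^+$ almost surely. There are at least $\sqrt m/(2AD)$ admissible values of $s$. Consequently
\[
\mP(\cR_J,\ 0\leq G_J\leq D)\leq\frac{20AD}{\sqrt m}\,\mP(\pi_k\in J^+).
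\]
Since $\sum_J\mP(\pi_k\in J^+)\leq3$, the proof is complete.
\end{proof}

Next we show that a competitive detour cannot stay close to $\pi$. The use of Harris' inequality for this purpose is taken from \cite{GH1,GH2}.

\begin{lemma}\label{slim}
There is an absolute constant $c_*\in(0,1)$ with the following property. Let $S$ and $t\in[0,1]$ be arbitrary, let $I\subset[0,n)$ be an interval of $r\geq\e^{92}n$ rows, and put $h=\lfloor r/A^2\rfloor$, $y=c_*h^{2/3}$. Outside a negligible event, every detour $\gamma$ from $a$ to $b$ which covers $I$ and satisfies $\om^t(\gamma)\geq T^t(a,b)-r^{1/3}$ has
\[
|\gamma_k-\pi_k|>y\quad\text{for at least $h/2$ rows }k\in I.
\]
\end{lemma}
\begin{proof}
Let $N=\lfloor r/h\rfloor-1$. Fix $0\leq j<h$ and a deterministic path $\Gamma$ from $(0,0)$ to $(n,n)$ with the property in Lemma \ref{reg}(b). Put
\[
k_i=\min I+j+ih,\qquad W_i=[\Gamma_{k_i}-y,\Gamma_{k_i}+y],\qquad0\leq i\leq N.
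\]
Let $\cE_{\Gamma,j}$ be the set of environments in which there is a path from some $u\in W_0\times\{k_0+1\}$ to some $v\in W_N\times\{k_N\}$ which avoids $\Gamma$, leaves row $k_i$ through $W_i$ for $0<i<N$, and has weight at least $g(v-u)-2Ar^{1/3}$.

Let $Y_i$ be the maximum of $\bar T$ over pairs from $W_{i-1}\times\{k_{i-1}+1\}$ to $W_i\times\{k_i\}$. Since $g$ is increasing and superadditive, $\om\in\cE_{\Gamma,j}$ implies $\sum_{i=1}^NY_i\geq-2Ar^{1/3}$. The variables $h^{-1/3}Y_i$ are independent and have uniformly exponential tails. By Theorem \ref{known}(ii) and Lemma \ref{osc}, their means are at most $-c$ once $c_*$ is small. As $Nh^{1/3}\geq cA^{4/3}r^{1/3}$, Bernstein's inequality gives
\[
\mP(\om\in\cE_{\Gamma,j})\leq e^{-cA^2}.
\]

The event $\cE_{\Gamma,j}$ is increasing and depends only on the weights off $\Gamma$, while $\{\pi=\Gamma\}$ is decreasing in these weights. Condition on the weights on $\Gamma$, the resampled set and the fresh weights, and apply Harris' inequality. After averaging we obtain
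\[
\mP(\pi=\Gamma,\ \om^t\in\cE_{\Gamma,j})\leq\mP(\pi=\Gamma)\,e^{-cA^2}.
\]
Sum over $\Gamma$ and $j$. By Markov's inequality, outside a negligible event, $\om^t\in\cE_{\pi,j}$ for fewer than $h/2$ values of $j$.

Suppose that $\gamma$ violates the conclusion. Then, for at least $h/2$ values of $j$, we have $|\gamma_{k_i}-\pi_{k_i}|\leq y$ for all $i$. The part of $\gamma$ in the rows $k_0+1,\dots,k_N$ avoids $\pi$, and its $\om^t$-weight is within $r^{1/3}$ of the optimum between its endpoints. Lemma \ref{reg}(c), applied to $\om^t$, shows that $\om^t\in\cE_{\pi,j}$ for these $j$. This is a contradiction.
\end{proof}

The two lemmas give the main estimate of this section.

\begin{theorem}\label{static}
Let $\e^{91}n\leq r\leq n$, $\eta>0$ and $0\leq k<n$. The probability that row $k$ is covered by a detour of height at least $r$ and cost at most $\eta r^{1/3}$ does not exceed $A^4(\eta+\e)$.
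\end{theorem}
\begin{proof}
We may assume $\eta\leq1/2$. Such a detour $\gamma$ covers one of the two intervals $I$ of $\lfloor r/2\rfloor$ rows which have $k$ as an endpoint, and $F_j(\gamma_j)\geq T_n-\eta r^{1/3}$ for all $j\in I$. Apply Lemma \ref{slim} with $t=0$. Outside a negligible event, the event of Lemma \ref{twin} with $D=\eta r^{1/3}$ then occurs in at least $cr/A^2$ rows of $I$. Here $\sqrt y\geq cA^{-2/3}r^{1/3}$. By Markov's inequality the probability is at most $CA^{11/3}\eta+Ce^{-cA}$.
\end{proof}

\section{Geodesics under Resampling}

In this section we show that a change of the geodesic forces a cheap detour in the original environment. The path $\pi^t$ itself does not serve, because it loses weight at the resampled vertices it has selected. As in \cite{GH2}, we replace it by a concatenation of geodesics for $\om$.

In the next two lemmas $\e$ is a resolution, and we assume
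\begin{equation}\label{ass}
t\leq n^{-1/3},\qquad|S|\geq\e n,\qquad\e^{90}n\leq r\leq n.
\end{equation}
Set
\[
\theta:=\sqrt{t\,(r\wedge|S|)}+\e r^{1/3}\leq2r^{1/3}.
\]

\begin{lemma}\label{stab}
Outside a negligible event, all pairs $u\leq v$ of height at most $2r$ satisfy
\begin{align*}
T(u,v)&\geq T^t(u,v)-A^2\theta\quad\text{if }u,v\in\pi^t,\\
T^t(u,v)&\geq T(u,v)-A^2\theta\quad\text{if }u,v\in\pi.
\end{align*}
\end{lemma}
\begin{proof}
By exchangeability it suffices to prove the first inequality. The parts of $\pi^t$ outside $S$ have the same weight in both environments. So we may assume that the height is at most $\rho:=2(r\wedge|S|)$. We also assume the conclusions of Lemma \ref{reg} for $\om$ and $\om^t$. Put $h=\lceil\e^3\rho\rceil$ and $w=\lfloor h^{2/3}\rfloor$.

If the height is at most $6h$, Lemma \ref{reg} gives $|T-T^t|(u,v)\leq CAh^{1/3}\leq CA\theta$. Otherwise, cut $\pi^t$ between $u$ and $v$ at two vertical edges, so that the outer pieces have height at most $h$ and the middle piece has endpoints $u',v'$ in rows belonging to $h\mZ$. The outer pieces have just been treated.

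Round the first coordinates of $u',v'$ down to $w\mZ$, obtaining $u'',v''$. There are at most $\e^{-C}$ possible pairs $(u'',v'')$. By Lemma \ref{osc}, outside a negligible event, the rounding changes $T-T^t$ by at most $2A\sqrt w\leq CA\theta$.

It remains to consider one fixed pair $(u'',v'')$. For $q\geq2$, products of exponential laws satisfy the Poincar\'e inequality $\|f-\mE f\|_q\leq Cq\|\,|\nabla f|\,\|_q$ (see \cite{BH}). Given the resampled set and the weights outside it, $T(u'',v'')$ and $T^t(u'',v'')$ are independent and equally distributed. The squared gradient of $T(u'',v'')$ in the remaining variables is the number of resampled vertices on its maximizer. Since the resampled set is independent of $\om$, this number is dominated by a binomial variable of mean $Ct\rho$. Hence
\[
\|T(u'',v'')-T^t(u'',v'')\|_q\leq Cq\big(\sqrt{t\rho}+\sqrt q\big).
\]
Take $q=A$ and note that $\sqrt A\leq\e r^{1/3}$. The difference is then at most $CA\theta$, except with probability $e^{-A}$. A union bound and concatenation of the three pieces finish the proof.
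\end{proof}

\begin{lemma}\label{proxy}
Outside a negligible event the following holds. If $\pi^t$ contains a detour with height in $[r,2r)$, then there is a detour of height at least $r/A^7$ and cost at most $A^3\theta$ which covers only rows covered by the first one.
\end{lemma}
\begin{proof}
Assume the conclusions of Lemma \ref{reg} for both environments, of Lemma \ref{stab}, and of Lemma \ref{slim} for the consecutive intervals of $\lfloor r/8\rfloor$ rows. Let $a,b$ be the endpoints of the given detour. It covers one of these intervals at distance at least $r/8$ from both $a_2$ and $b_2$. In that interval there is a row $k$ for which $x:=\pi^t_k$ satisfies
\begin{equation}\label{wide}
|x-\pi_k|\geq cA^{-4/3}r^{2/3}.
\end{equation}
By Lemma \ref{stab},
\[
T\big(a,(x,k)\big)+T\big((x,k+1),b\big)\geq T^t(a,b)-2A^2\theta\geq T(a,b)-3A^2\theta.
\]
The path which realizes the left side contains a detour $\gamma$ with $\gamma_k=x$ and cost at most $A^3\theta$. We only have to bound its height from below.

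Suppose that its height is less than $H=r/A^7$. Then $|x-\pi_k|\leq2H$ by Lemma \ref{reg}(b). Choose $u,v\in\pi$ in the rows $k\mp\lceil100H\rceil$, and set
\[
\varphi(z)=g\big((z,k)-u\big)+g\big(v-(z,k+1)\big)\leq g(v-u).
\]
For $z$ between $x$ and $\pi_k$ both slopes lie in $[1/2,2]$, so that $\varphi''(z)\leq-c/H$. Using $\pi$, and $\pi$ modified along $\gamma$, we get from Lemma \ref{reg}(c)
\[
\varphi(\pi_k)\wedge\varphi(x)\geq g(v-u)-CAH^{1/3}-A^3\theta.
\]
Evaluating $\varphi$ at the midpoint gives
\[
|x-\pi_k|^2\leq CH\big(AH^{1/3}+A^3\theta\big)\leq CA^{-4}r^{4/3},
\]
which contradicts (\ref{wide}).
\end{proof}

We now put the scales together. From here on, sums and unions in $r$ run over the powers of two in $[n^{1/10},n]$. Given $\e\in[n^{-1/200},\e_0]$, set
\begin{equation}\label{scales}
\e_r=(\e r/n)\vee n^{-1/100},\qquad A_r=A(\e_r).
\end{equation}
Each $\e_r$ is a resolution with $\e_r^{90}n\leq r$, and
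\begin{equation}\label{sum}
A_r\leq\log^2\frac n{\e r},\qquad\sum_rA_r^{17}\e_r\leq\e^{3/4}.
\end{equation}

\begin{proposition}\label{multi}
Let $\e\in[n^{-1/200},\e_0]$, $t\leq n^{-1/3}$, $|S|\geq\e n$ and $0\leq k<n$. Put
\[
\eta_r=r^{-1/3}\sqrt{t\,(r\wedge|S|)}+\e_r.
\]
Let $\cD_{k,r}$ be the event, determined by $\om$, that some detour of height at least $r/A_r^7$ and cost at most $A_r^3\eta_rr^{1/3}$ covers only rows in $[k-2r,k+2r]$. Let $\cD_k=\bigcup_r\cD_{k,r}$. Then
\[
\mP(\cD_{k,r})\leq A_r^{17}\eta_r,\qquad\mP(\pi^t_k\neq\pi_k,\ \cD_k^c)\leq\e^{10}.
\]
\end{proposition}
\begin{proof}
A detour as in $\cD_{k,r}$ covers one of $CA_r^7$ fixed rows. Theorem \ref{static}, at resolution $\e_r$ and height $r/A_r^7$, bounds its probability by $CA_r^{7+4+16/3}\eta_r$. This proves the first estimate.

If $\pi_k^t\neq\pi_k$, then $\pi^t$ contains a detour covering row $k$. Suppose that its height is at least $2n^{1/10}$. Then Lemma \ref{proxy}, at resolution $\e_r$ for the appropriate $r$, shows that $\cD_k$ occurs. The exceptional events have total probability at most $C\sum_re^{-cA_r}$.

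Suppose that its height is smaller, and let $a,b$ be its endpoints. By Lemma \ref{reg}(b), the rectangle spanned by $a,b$ lies within distance $Cn^{1/10}$ of $(\pi_k,k)$. It contains a resampled vertex, because the maximizer from $a$ to $b$ has changed. The resampled set is independent of $\pi$, so this has probability at most $Ctn^{1/5}\leq Cn^{-2/15}$. All these errors add up to less than $\e^{10}$.
\end{proof}

We can now prove (\ref{intro1}).

\begin{theorem}\label{main1}
There is a constant $\tau_0>0$ with the following property. Let every weight be resampled with probability $t=\tau n^{-1/3}$, where $n^{-1/200}\leq\tau\leq\tau_0$. Then
\[
\frac{\tau^{1/2}}{\log^{35}(1/\tau)}\leq\frac{\mE|\pi\setminus\pi^t|}n\leq\tau^{1/2}\log^{35}(1/\tau).
\]
The upper bound also holds for each of the probabilities $\mP(\pi_k^t\neq\pi_k)$.
\end{theorem}
\begin{proof}
Put $p_k=\mP(\pi^t_k\neq\pi_k\mid\om)$. The number of vertices avoided by a detour lies between its height and the sum of its height and width. By the symmetry between rows and columns,
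\begin{equation}\label{count}
\sum_k\mE p_k\leq\mE|\pi\setminus\pi^t|\leq2\sum_k\mE p_k.
\end{equation}

(Upper bound) Apply Proposition \ref{multi} with $S=[0,n]$ and $\e=\tau$. Then $\eta_r=\tau^{1/2}(r/n)^{1/6}+\e_r$, and (\ref{sum}) gives
\[
\mP(\cD_k)\leq L\tau^{1/2},\qquad L:=C\log^{34}(1/\tau).
\]
Thus $\mE p_k\leq L\tau^{1/2}+\tau^{10}$.

(Lower bound) By Theorem \ref{known}(i), $\Var(T_n)\leq Cn^{2/3}$. Take $s=Kn^{-1/3}$ with a large constant $K$. Lemma \ref{chaos} gives $\mE|\pi\cap\pi^s|\leq n/2$, so that $\sum_k\mP(\pi_k^s\neq\pi_k)\geq n/2$. By Lemma \ref{buser} with $X=\pi_k$,
\[
\frac1n\sum_k\mE\sqrt{p_k}\geq c\tau^{1/2}.
\]
On the other hand, splitting according to $\cD_k$ and using the Cauchy--Schwarz inequality, we have
\[
\mE\sqrt{p_k}\leq\big(L\tau^{1/2}\,\mE p_k\big)^{1/2}+\tau^5.
\]
Jensen's inequality now yields $n^{-1}\sum_k\mE p_k\geq c\tau^{1/2}/L$. We conclude by (\ref{count}).
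\end{proof}

\section{Near-Optimal Paths}

In this section we prove (\ref{intro2}). The exponent can be guessed as follows. There are about $1/\delta$ places for a detour of height $\delta n$. Each has a typical cost of order $(\delta n)^{1/3}$, and the smallest of these costs should be smaller by a factor $\delta$. The costs are not independent, and the last step of the proof below deals with this.

\begin{theorem}\label{main2}
There are constants $\delta_0,C_0>0$ such that, for $n^{-1/400}\leq\delta\leq\delta_0$, with probability at least $1-1/\log(1/\delta)$,
\[
\frac{\delta^{4/3}n^{1/3}}{\log^{C_0}(1/\delta)}\leq\Delta_n(\delta)\leq\delta^{4/3}n^{1/3}\log^{C_0}(1/\delta).
\]
\end{theorem}
\begin{proof}
Let $\e=\delta^2$ and $A=A(\e)$, and use the notation (\ref{scales}). It is enough to show that each inequality fails with probability at most $C/A$.

\medskip
(Lower bound)

Put $D=A^{-5}\delta^{4/3}n^{1/3}$ and $\beta=2D/(\delta n)$. Suppose that a path avoids at least $\delta n$ vertices of $\pi$ and has weight at least $T_n-D$. Those of its detours whose cost exceeds $\beta$ per avoided vertex avoid at most $\delta n/2$ vertices in total. Hence at least $\delta n/2$ vertices are avoided by the other detours. Each of these, if it avoids $m$ vertices, costs at most $\beta m\wedge D$.

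If $m\leq n^{1/2}$, the cost is at most $n^{-1/6}$. Given all other weights, a vertex $v$ lies on $\pi$ when $\om_v$ exceeds a level $\kappa\geq0$. It can then be avoided at this cost only if $\om_v\leq\kappa+n^{-1/6}$. By the lack of memory of the exponential law, the expected number of such vertices is at most $(2n+1)n^{-1/6}$.

If $m>n^{1/2}$, then by Lemma \ref{reg}(b) the height is at least $m/3$. When the height is in $[r,2r)$, the cost is at most $\sigma_rr^{1/3}$, where
\[
\sigma_r=12A^{-5}\delta\,\min\Big\{\Big(\frac r{\delta n}\Big)^{2/3},\Big(\frac{\delta n}r\Big)^{1/3}\Big\}.
\]
By Theorem \ref{static} and (\ref{sum}), the expected number of rows which can be covered by such detours is at most
\[
n\sum_rA_r^4(\sigma_r+\e_r)\leq C\delta n/A.
\]
Each covered row accounts for at most three avoided vertices. Markov's inequality now gives $\mP(\Delta_n(\delta)\leq D)\leq C/A$.

\medskip
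(Upper bound)

Set
\[
B=\lceil A^{150}\rceil,\qquad R=\lceil B^2\delta n\rceil,\qquad N=\lfloor n/R\rfloor,\qquad\eta=B^4\delta,
\]
so that $N\eta\geq B^2/2$. Call a detour \emph{cheap} if its height is at least $\delta n$ and its cost is at most $A^4\eta R^{1/3}$. A cheap detour gives the required bound on $\Delta_n(\delta)$. Let $\cG$ be the event that there is none.

For $0\leq i<N$, let $S_i$ consist of the rows $iR,\dots,(i+1)R-1$, and write $\cF_i=\cF_{S_i}$. Let $\cC_i$ be the event that some cheap detour covers only rows within distance $2BR$ of $S_i$. Let $\om^{(i)}$ be obtained by resampling all weights in $S_i$, and denote its geodesic and passage time by $\pi^{(i)}$ and $T_n^{(i)}$. We prove $\mP(\cG)\leq C/A$ in four steps.

\smallskip
{\it (Step 1)}
Replace the part of $\pi^{(i)}$ in $S_i$ by the maximizer for $\om$ with the same endpoints, and call the resulting path $\gamma^{(i)}$. By Lemma \ref{reg} for both environments, outside a negligible event, $\om(\gamma^{(i)})\geq T_n^{(i)}-2AR^{1/3}$. Using this also with the environments exchanged, we get
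\begin{equation}\label{splice}
|T_n-T_n^{(i)}|\leq2AR^{1/3},\qquad\om(\gamma^{(i)})\geq T_n-4AR^{1/3}.
\end{equation}
Theorem \ref{known}(i) gives $\mE|T_n-T_n^{(i)}|^4\leq Cn^{4/3}$. Therefore
\begin{equation}\label{condvar}
\mE\Var(T_n\mid\cF_i)=\tfrac12\mE|T_n-T_n^{(i)}|^2\leq3A^2R^{2/3}.
\end{equation}

\smallskip
{\it (Step 2)}
We show that there is an event $\cO_i\in\cF_i$ such that
\begin{equation}\label{create}
\mP(\cO_i^c)\leq C/A,\qquad\mP(\cC_i\mid\cF_i)\geq\eta/A^3\quad\text{on }\cO_i.
\end{equation}
Resample only in $S=S_i$, with the probabilities
\[
t=\eta^2R^{-1/3}\leq n^{-1/3},\qquad s=A^4R^{-1/3},
\]
and put $p_k=\mP(\pi_k^t\neq\pi_k\mid\om)$. By Lemma \ref{chaos}, (\ref{condvar}) and Markov's inequality, with probability at least $1-6/A^2$ we have $\sum_{k\in S_i}\mP(\pi_k^s\neq\pi_k\mid\cF_i)\geq R/2$. On this event Lemma \ref{buser} gives
\begin{equation}\label{low}
\frac1R\sum_{k\in S_i}\mE\big(\sqrt{p_k}\mid\cF_i\big)\geq\frac\eta{64A^2}.
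\end{equation}

In Proposition \ref{multi} we now have
\[
\eta_r=\eta\min\{(r/R)^{1/6},(R/r)^{1/3}\}+\e_r.
\]
If $R/B\leq r\leq BR$, then $A_r\leq3A$, $r/A_r^7\geq\delta n$ and $\eta_rr^{1/3}\leq2\eta R^{1/3}$. So $\cD_{k,r}\subset\cC_i$ for these $r$ and all $k\in S_i$. It follows that $R^{-1}\sum_{k\in S_i}\sqrt{p_k}\leq1_{\cC_i}+W$, where
\[
W:=\frac1R\sum_{k\in S_i}\Big(\sqrt{p_k}\,1_{\cD_k^c}+\sum_{r\notin[R/B,BR]}1_{\cD_{k,r}}\Big).
\]
By Proposition \ref{multi} and (\ref{sum}),
\[
\mE W\leq\e^5+CA^{17}B^{-1/7}\eta+\e^{3/4}\leq\eta/A^4.
\]
Thus $\mE(W\mid\cF_i)\leq\eta/A^3$ with probability at least $1-1/A$. Together with (\ref{low}), this proves (\ref{create}).

\smallskip
{\it (Step 3)}
We show that resampling $S_i$ usually changes the geodesic only near $S_i$. Let $\cL_i$ be the event that $\pi^{(i)}_k=\pi_k$ for all $k$ at distance at least $2BR$ from $S_i$. It is symmetric in $\om$ and $\om^{(i)}$. Let $\cK_i$ be the event that no detour of height at least $BR$ and cost at most $4AR^{1/3}$ covers a row at distance exactly $BR$ from $S_i$. It depends only on $\om$, and by Theorem \ref{static}
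\[
\mP(\cK_i^c)\leq2A^4(4AB^{-1/3}+\e)\leq1/A.
\]

We claim that $\cK_i$ and (\ref{splice}) imply $\cL_i$. Suppose that $\pi^{(i)}_k\neq\pi_k$ for some $k$ at distance at least $2BR$ from $S_i$. The detour of $\pi^{(i)}$ which covers row $k$ must reach $S_i$, since otherwise the maximizer between its endpoints could not have changed. Outside $S_i$ the path $\gamma^{(i)}$ agrees with $\pi^{(i)}$. Hence $\gamma^{(i)}$ contains a detour which covers all rows between $S_i$ and $k$. By (\ref{splice}) its cost is at most $4AR^{1/3}$, contrary to $\cK_i$.

\smallskip
{\it (Step 4)}
Consider
\[
J:=\sum_{i<N}\mP\big(\om\in\cG,\ \om^{(i)}\in\cC_i,\ \cL_i\big).
\]
Given $\om$, the probability of $\{\om^{(i)}\in\cC_i\}$ is $\mP(\cC_i\mid\cF_i)$. By Steps 2 and 3,
\begin{equation}\label{Jlow}
J\geq\sum_{i<N}\Big(\frac\eta{A^3}\mP(\cG\cap\cO_i\cap\cK_i)-Ce^{-cA}\Big)\geq\frac{N\eta}{A^3}\Big(\mP(\cG)-\frac CA\Big).
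\end{equation}
Since $(\om,\om^{(i)})$ is exchangeable, we also have
\[
J=\sum_{i<N}\mP\big(\om\in\cC_i,\ \om^{(i)}\in\cG,\ \cL_i\big).
\]
Suppose that $\om\in\cC_j$ for some $j$ with $|i-j|>5B$, and that $\cL_i$ occurs. In the rows met by the corresponding cheap detour, neither the weights nor the geodesic have changed. So it is a cheap detour for $\om^{(i)}$ too, and $\om^{(i)}\notin\cG$.

Thus, for a given $\om$, an index $i$ can contribute only if it belongs to $\{j:\om\in\cC_j\}$ and lies within $5B$ of the smallest element of this set. We conclude that $J\leq5B+1$. Comparing with (\ref{Jlow}) and recalling that $N\eta\geq B^2/2$, we obtain
\[
\mP(\cG)\leq\frac CA+\frac{CA^3}B\leq\frac CA.
\]
The proof is complete.
\end{proof}

\section{Applications}

\subsection{The Threshold for the Overlap}

For exponential weights $\Var(T_n)$ is of order $n^{2/3}$. In this case \cite[Conjecture 1.2]{ADS} states that $\mE|\pi\cap\pi^t|$ is of order $n$ whenever $tn^{1/3}\to0$. The next result contains this statement. We resample in all rows and put
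\[
O_n(t):=\frac{\mE|\pi\cap\pi^t|}{2n+1}.
\]

\begin{corollary}
Let $t_n\in[0,1]$. Then $O_n(t_n)\to1$ if and only if $t_nn^{1/3}\to0$, and $O_n(t_n)\to0$ if and only if $t_nn^{1/3}\to\infty$.
\end{corollary}
\begin{proof}
The function $O_n$ has the form of the right side of (\ref{ES}); in particular it is decreasing. The first equivalence therefore follows from the two bounds of Theorem \ref{main1}, applied with fixed small $\tau$.

If $t_nn^{1/3}\to\infty$, then $O_n(t_n)\to0$ by Lemma \ref{chaos}; this is the theorem of \cite{ADS}. Conversely, Jensen's inequality gives
\[
O_n\big(1-(1-t)^K\big)\geq O_n(t)^K,\qquad K\geq1.
\]
Choose $t=\tau n^{-1/3}$, with $\tau$ so small that $O_n(t)\geq1/2$ for large $n$. Since $1-(1-t)^K\sim K\tau n^{-1/3}$, the overlap stays bounded away from zero along any subsequence on which $t_nn^{1/3}$ is bounded.
\end{proof}

\subsection{The Energy Scale of a Second Valley}

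For $a\geq0$, let
\[
V_n(a):=\max\{|\pi\setminus\gamma|/n:\ \om(\gamma)\geq T_n-a\}.
\]
This measures how far from the ground state one can go with energy $a$.

\begin{corollary}
Let $a_n\geq0$. Then $V_n(a_n)\to0$ in probability if and only if $a_n=o(n^{1/3})$. Moreover, for every $\alpha>0$,
\[
\lim_{u\downarrow0}\ \liminf_{n\to\infty}\ \mP\big(u^{3/4+\alpha}\leq V_n(un^{1/3})\leq u^{3/4-\alpha}\big)=1.
\]
\end{corollary}
\begin{proof}
By (\ref{Delta}), $V_n(a)\geq\delta$ if and only if $\Delta_n(\delta)\leq a$. For the limit we may assume $\alpha<3/4$, and apply Theorem \ref{main2} with $\delta=u^{3/4\pm\alpha}$. The equivalence follows from the limit, because $V_n$ is increasing.
\end{proof}

\end{document}
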